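\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Pd}{\mathbb P^*}
\newcommand{\MI}{\mathrm I}
\newcommand{\mm}{\mathfrak m}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Densities of self-affine measures]{Integrability and stability of \\ absolutely continuous self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an absolutely continuous self-affine measure on $\R^d$ with Zariski dense linear parts has a density in $L^q$ for some $q>1$. At the critical value of the entropy the density is bounded. Above it the density lies in a fractional Sobolev space, and all nearby self-affine measures are absolutely continuous too. In contrast with the self-similar case, the proof uses no covering argument. No separation or Diophantine condition is assumed.
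\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Self-affine measures are the basic examples of stationary measures for non-conformal contractions. It is a long-standing problem to decide which of them are absolutely continuous and to describe their densities. The problem was first studied for Bernoulli convolutions. Solomyak \cite{So} found $L^2$ densities for almost every parameter in $(1/2,1)$, Shmerkin \cite{Sh} found $L^q$ densities outside a set of dimension zero, and Varj\'u \cite{Va} gave explicit algebraic examples with density in $L\log L$. Recently Kittle--Kogler \cite{KK} proved that \emph{every} absolutely continuous self-similar measure has a density in $L^q$ for some $q>1$.

For self-affine measures, the dimension theory has been developed by B\'ar\'any--Hochman--Rapaport \cite{BHR}, Hochman--Rapaport \cite{HR} and Li--Pan--Zhang \cite{LPZ}, among others. Absolute continuity for almost all translations is due to Jordan--Pollicott--Simon \cite{JPS}, and Feng--Feng \cite{FF} obtained continuous densities for almost all translations under a stronger hypothesis. Absolute continuity of projections of planar self-affine measures is studied by Algom--Rodriguez Hertz--Wang \cite{ARW}.

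These results leave open two questions about an individual absolutely continuous self-affine measure. Is its density in $L^q$ for some $q>1$? Does absolute continuity survive a small perturbation? The proof in \cite{KK} compares cylinder sets with balls and applies the Vitali covering lemma. Self-affine cylinders are thin ellipsoids pointing in many directions, and for such families the covering lemma is false. As for the second question, there are supercritical families of self-similar measures in which the singular parameters are dense although almost every member is absolutely continuous \cite{SV}.

In this paper, we answer both questions in every dimension $d\ge2$ when the linear parts are Zariski dense. Our approach is to ask whether a point of $\R^d$ determines the hyperplane along which the cylinders through it are flattened. If it does not, we obtain a spectral gap for the transfer operator on $L^q$. If it does, we recover the cylinders from the resulting field of hyperplanes and bound their overlaps.

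The statement requires a few definitions. A \emph{system} $\Phi=(\varphi_i,p_i)_{i\in S}$ consists of finitely many invertible affine maps $\varphi_i(y)=A_iy+b_i$ of $\R^d$ with $\|A_i\|<1$, together with positive weights $p_i$ of sum $1$. Its self-affine measure is the unique probability measure with $\mu=\sum_ip_i\,\varphi_i\mu$. We call $\Phi$ \emph{Zariski dense} if the Zariski closure of the group generated by the $A_i$ contains $SL_d(\R)$. Put
\[
\chi=-\sum_ip_i\log|\det A_i|,\qquad h=\lim_{n\to\infty}\frac1nH(\varphi_{\omega_1}\cdots\varphi_{\omega_n}),
\]
where the $\omega_k$ are independent with law $p$ and $H$ is the Shannon entropy. For a word $w=i_1\cdots i_n$ write $\varphi_w=\varphi_{i_1}\cdots\varphi_{i_n}$. As in \cite{Ze}, the system has the \emph{weak separation property} if the identity is not an accumulation point of the maps $\varphi_u^{-1}\varphi_w$. We topologize the systems with index set $S$ by the parameters $(A_i,b_i,p_i)$. Our main result is the following.

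\begin{theorem}\label{thm:intro}
Let $d\ge2$, and let $\Phi$ be a Zariski dense system whose self-affine measure is absolutely continuous with density $f$. Then $f\in L^q(\R^d)$ for some $q>1$. More precisely, $h\ge\chi$ and the following hold.
\begin{enumerate}
\item If $h=\chi$, then $f$ is bounded and $\Phi$ has the weak separation property.
\item If $h>\chi$, then there are $q>1$ and a neighborhood of $\Phi$ in which every system has an absolutely continuous self-affine measure, with density in $W^{s,q}(\R^d)$ for some $s>0$.
\end{enumerate}
\end{theorem}

In particular, the almost everywhere theorem of \cite{JPS} holds on an open set.

\begin{corollary}\label{cor:intro}
Fix weights $p_i$ and Zariski dense matrices $A_i$ with $\|A_i\|<1/2$ and $H(p)>\chi$. For all translations $(b_i)$ in an open set of full Lebesgue measure, the self-affine measure has a density in $W^{s,q}(\R^d)$ for some $s>0$ and $q>1$.
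\end{corollary}

Stability can fail in case (1); see Remark~\ref{rem:example}. We do not treat linear parts that are not Zariski dense, and we do not decide which systems with $h>\chi$ are absolutely continuous.

Several ingredients have antecedents. Passing from almost invariant vectors to an invariant measure on a projective space of frequencies is an idea used by Burger \cite{Bu}. Deducing invariance from an equality of entropies follows Ledrappier \cite{Le} and Kaimanovich--Vershik \cite{KV}. Transversality of directions was used by Tsujii \cite{Ts} to prove absolute continuity, and by DeWitt--Dolgopyat \cite{DD} to bound the essential spectral radius for conservative random diffeomorphisms; see also \cite{BEFR}. Lemma~\ref{lem:elliptic} is in the spirit of rigidity theorems for differential inclusions such as \cite{CK}. Comparing weights with volumes under weak separation, as we do in Section~\ref{sec:main}, goes back to Lau--Ngai--Rao \cite{LNR} in the self-similar case.

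The paper is arranged as follows. In Section~\ref{sec:prelim}, we define rigid systems and relate rigidity to entropy (Lemma~\ref{lem:entropy}). In Section~\ref{sec:transfer}, we prove a spectral gap for systems that are not rigid (Proposition~\ref{prop:gap}). In Section~\ref{sec:wsp}, we show that rigid systems are weakly separated (Proposition~\ref{prop:wsp}). In Section~\ref{sec:main}, we bound their overlaps (Lemma~\ref{lem:multiplicity}) and deduce Theorem~\ref{thm:intro}.

\section{Preliminaries}\label{sec:prelim}

In this section, we set up the symbolic coding and collect the facts about random matrices and defect measures that we need. Throughout the paper, $d\ge2$ and $\Phi$ is Zariski dense.

Fix a closed ball $B$ which every $\varphi_i$ maps into its interior. The same is then true for all nearby systems. For a word $w$, let $A_w$ and $p_w$ be the corresponding products. For an affine map $g$, let $Dg$ be its linear part and put $J(g)=|\det Dg|$.

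Give $S^{\mathbb Z}$ the product measure $\Prob=p^{\mathbb Z}$ and the shift $\sigma$. The \emph{past} of $\omega$ is $\omega^-=(\omega_n)_{n\le0}$, and its \emph{future} is $(\omega_n)_{n\ge1}$. Put $\omega|n=\omega_1\cdots\omega_n$. The point $x(\omega)=\lim_n\varphi_{\omega|n}(0)$ depends on the future and has law $\mu$.

Let $\Pd$ be the projective space of the dual of $\R^d$. An invertible affine map $g$ acts on $\R^d\times\Pd$ by $\hat g(y,\eta)=(gy,\eta\circ Dg^{-1})$.

\begin{proposition}[\cite{GM}, \cite{BL}, \cite{BQ}]\label{prop:oseledets}
The cocycle $A_{\omega|n}^{-1}$ has simple Lyapunov exponents $0<\chi_1<\dots<\chi_d$. Let $E_1(\omega),\dots,E_d(\omega)$ be its Oseledets lines, so that $A_{\omega_1}^{-1}E_j(\omega)=E_j(\sigma\omega)$. Put
\[
F_j=E_1\oplus\dots\oplus E_j,\qquad G_j=E_j\oplus\dots\oplus E_d,
\]
and let $\xi(\omega)\in\Pd$ be the annihilator of $F_{d-1}(\omega)$.
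\begin{enumerate}
\item The spaces $F_j$ depend only on the future, and the spaces $G_j$ only on the past.
\item For $j<d$ the law of $F_j$ has no atoms. The law of the flag $(G_j)_j$ has Zariski dense support in the flag variety.
\item For every $\eta\in\Pd$, we have $\eta\circ A_{\omega|n}^{-1}\to\xi(\omega)$ in probability.
\end{enumerate}
\end{proposition}

By the Oseledets theorem, every measurable invariant subbundle of this cocycle is the sum of a fixed subset of the $E_j$.

Put $\hat x=(x,\xi)$, so that $\hat x(\omega)=\hat\varphi_{\omega_1}\hat x(\sigma\omega)$, and let $\hat\mu$ be the law of $\hat x$. By Proposition~\ref{prop:oseledets}(3), $\hat\mu$ is the only probability measure on $B\times\Pd$ satisfying $\hat\mu=\sum_ip_i\,\hat\varphi_i\hat\mu$.

\begin{definition}
The system $\Phi$ is \emph{rigid} if $\xi(\omega)$ is almost surely equal to a Borel function of $x(\omega)$.
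\end{definition}

We write $\MI(\cdot\,;\cdot)$ for mutual information, and $\pi_i(y)=\Prob(\omega_1=i\mid x=y)$. Thus $p_i\,\varphi_i\mu=\pi_i\,\mu$.

\begin{lemma}\label{lem:entropy}
We have $\MI(\omega_1;x)\le\MI(\omega_1;\hat x)\le h$. If $\MI(\omega_1;x)=\MI(\omega_1;\hat x)$, then $\Phi$ is rigid. If $\mu$ is absolutely continuous, then $\MI(\omega_1;x)=\chi$.
\end{lemma}

\begin{proof}
The first inequality is clear. We have $\hat x(\omega)=\hat\varphi_{\omega|n}\hat x(\sigma^n\omega)$, where $\hat x(\sigma^n\omega)$ is independent of $\omega|n$. The chain rule gives $\MI(\omega|n;\hat x)=n\,\MI(\omega_1;\hat x)$, and likewise for $x$. Also $\MI(\omega|n;\hat x)\le H(\varphi_{\omega|n})$, which proves the second inequality.

If $\MI(\omega_1;x)=\MI(\omega_1;\hat x)$, then $\MI(\omega|n;\xi\mid x)=0$ for all $n$. So $\xi$ is conditionally independent of the future given $x$. Being a function of the future, it is a function of $x$.

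If $\mu$ has density $f$, then Bayes' formula gives
\[
\log\pi_{\omega_1}(x(\omega))-\log\frac{p_{\omega_1}}{J(\varphi_{\omega_1})}=\log f(x(\sigma\omega))-\log f(x(\omega)).
\]
The left side is integrable. An integrable coboundary has mean zero, as one sees by truncating $\log f$ and using dominated convergence. Hence $H(\omega_1\mid x)=H(p)-\chi$.
\end{proof}

We also use the defect measures, or $H$-measures, of Tartar and G\'erard. We normalize the Fourier transform $\mathcal F$ to be unitary.

\begin{proposition}[\cite{Ta}, \cite{Ge}]\label{prop:defect}
Let $e_n\to0$ weakly in $L^2(B)$. After passing to a subsequence, there is a finite positive measure $\mm$ on $B\times\Pd$ such that
\[
\int|\mathcal F(ae_n)(\eta)|^2\,\psi([\eta])\,d\eta\longrightarrow\int|a(y)|^2\psi(\eta)\,d\mm(y,\eta)
\]
for all continuous functions $a$ on $B$ and $\psi$ on $\Pd$.
\end{proposition}

\section{Transfer operators}\label{sec:transfer}

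In this section, we treat systems that are not rigid. We bound the essential spectral radius of the transfer operator, and obtain Sobolev regularity as a consequence.

The \emph{transfer operator} of $\Phi$ acts on the complex space $L^q(B)$ by
\[
T_\Phi u=\sum_ic_i\;u\circ\varphi_i^{-1},\qquad c_i=p_i/J(\varphi_i),
\]
where functions are extended by zero outside $B$.

\begin{proposition}\label{prop:gap}
Suppose that $\MI(\omega_1;x)=\chi$ and that $\Phi$ is not rigid. Then there is $q>1$ such that, for every $\Phi'$ near $\Phi$, the operator $T_{\Phi'}$ has essential spectral radius less than $1$ on $L^q(B)$.
\end{proposition}

\begin{proof}
Suppose not, and put $\varepsilon_n=1/n$ and $q_n=1+\varepsilon_n$. Then there are systems $\Phi_n=(\varphi_{n,i},p_{n,i})\to\Phi$ whose operators $T_n$ have essential spectral radius at least $1$ on $L^{q_n}(B)$. We will show that $\Phi$ is rigid, passing to subsequences as needed.

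\medskip
\emph{Step 1: approximate eigenfunctions.}
Let $\lambda_n$ be a point of largest modulus in the essential spectrum of $T_n$. The operator $T_n-\lambda_n$ is a limit of Fredholm operators but is not Fredholm. By stability of the index \cite[Chapter IV, \S5]{Ka}, it is not semi-Fredholm. Hence it is not bounded below on any closed subspace of finite codimension. We may therefore choose $u_n$, with integral zero over each dyadic cube of side $2^{-n}$, such that
\begin{equation}\label{eq:approx}
\|u_n\|_{q_n}=1,\qquad\|T_nu_n-\lambda_nu_n\|_{q_n}\le\varepsilon_n^2.
\end{equation}
Write $u_n=\rho_n^{1/q_n}\vartheta_n$, where $\rho_n$ is a probability density and $|\vartheta_n|=1$. Put
\[
\tau_n=T_n\rho_n,\qquad\pi_{n,i}=c_{n,i}\,\frac{\rho_n\circ\varphi_{n,i}^{-1}}{\tau_n},\qquad\vartheta_{n,i}=\vartheta_n\circ\varphi_{n,i}^{-1}.
\]
Where $\tau_n=0$, let $(\pi_{n,i})_i$ be any probability vector. Then $\int\tau_n\pi_{n,i}=p_{n,i}$ and
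\begin{equation}\label{eq:Tu}
T_nu_n=\tau_n^{1/q_n}\sum_i\pi_{n,i}^{1/q_n}c_{n,i}^{1-1/q_n}\vartheta_{n,i}.
\end{equation}

\emph{Step 2: entropy and phases.}
Uniformly over probability vectors $\theta$, Taylor's formula gives
\[
\Big(\sum_i\theta_i^{1/q_n}c_{n,i}^{1-1/q_n}\Big)^{q_n}=1+\varepsilon_n\sum_i\theta_i\log\frac{c_{n,i}}{\theta_i}+O(\varepsilon_n^2).
\]
Put $H_n=-\int\tau_n\sum_i\pi_{n,i}\log\pi_{n,i}\le\log|S|$. By \eqref{eq:approx} and \eqref{eq:Tu},
\[
(|\lambda_n|-\varepsilon_n^2)^{q_n}\le1+\varepsilon_n\Big(\sum_ip_{n,i}\log c_{n,i}+H_n\Big)+O(\varepsilon_n^2).
\]
Since $|\lambda_n|\ge1$, we may assume that $\lambda_n\to\lambda$ with $|\lambda|=1$. Moreover, by the hypothesis on $\MI(\omega_1;x)$,
\begin{equation}\label{eq:Hn}
\liminf_nH_n\ge H(p)-\chi=H(\omega_1\mid x).
\end{equation}

The map $N_n(z)=z|z|^{\varepsilon_n}$ satisfies $|N_n(z)-N_n(z')|\le2|z-z'|\max(|z|,|z'|)^{\varepsilon_n}$. By \eqref{eq:approx} and H\"older's inequality, $N_n(T_nu_n)-N_n(\lambda_nu_n)\to0$ in $L^1$. In view of \eqref{eq:Tu}, this says that
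\begin{equation}\label{eq:L1}
\Big\|\tau_n\sum_i\pi_{n,i}\vartheta_{n,i}-\lambda\rho_n\vartheta_n\Big\|_1\longrightarrow0.
\end{equation}
Taking absolute values, we get $\int(\rho_n-\tau_n)_+\to0$. Both functions have integral $1$, so $\|\rho_n-\tau_n\|_1\to0$. Every weak limit of $\rho_n\,dy$ is therefore stationary for $\Phi$, and so $\rho_n\,dy\to\mu$ weakly. Multiplying \eqref{eq:L1} by $\overline{\lambda\vartheta_n}$ and integrating, we also get
\begin{equation}\label{eq:phase}
\int\tau_n\sum_i\pi_{n,i}\,|\vartheta_{n,i}-\lambda\vartheta_n|^2\longrightarrow0.
\end{equation}

\emph{Step 3: square roots.}
Let $\delta>0$. By Lusin's theorem there are positive continuous functions $\beta_i$ on $B$ with sum $1$ such that
\[
\sum_i\int\pi_i\log\frac{\pi_i}{\beta_i}\,d\mu\le\delta .
\]
By Pinsker's inequality, $\beta_i\to\pi_i$ in $L^1(\mu)$ as $\delta\to0$. The measures $\tau_n\pi_{n,i}\,dy$ converge weakly to $p_i\,\varphi_i\mu=\pi_i\mu$. Since the squared Hellinger distance is at most the relative entropy, \eqref{eq:Hn} gives
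\begin{equation}\label{eq:hell}
\limsup_n\int\tau_n\sum_i\big(\sqrt{\pi_{n,i}}-\sqrt{\beta_i}\big)^2\le\limsup_n\Big(-H_n-\sum_i\int\tau_n\pi_{n,i}\log\beta_i\Big)\le\delta.
\end{equation}

Put $v_n=\sqrt{\rho_n}\,\vartheta_n$, a unit vector in $L^2(B)$. Consider the unitary operators $U_{n,i}v=J(\varphi_{n,i})^{-1/2}\,v\circ\varphi_{n,i}^{-1}$ on $L^2(\R^d)$. Then $\sqrt{p_{n,i}}\,U_{n,i}v_n=\sqrt{\tau_n\pi_{n,i}}\,\vartheta_{n,i}$. From \eqref{eq:phase}, \eqref{eq:hell} and $\|\rho_n-\tau_n\|_1\to0$, we obtain
\begin{equation}\label{eq:vn}
\limsup_n\big\|\sqrt{p_i}\,U_{n,i}v_n-\lambda\sqrt{\beta_i}\,v_n\big\|_2\le\sqrt\delta .
\end{equation}

We may assume that $v_n\to v$ weakly. We claim that $\|v\|_2<1$. Otherwise the convergence is strong, and $u_n=v_n|v_n|^{2/q_n-1}\to v|v|$ in $L^1(B)$. Then $v|v|$ has integral zero over every dyadic cube, so $v=0$, which is absurd.

Put $e_n=v_n-v$. The operators $U_{n,i}$ and their adjoints converge strongly. By weak lower semicontinuity of the norm, \eqref{eq:vn} also holds with $v$ in place of $v_n$. Thus
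\begin{equation}\label{eq:en}
\limsup_n\big\|\sqrt{p_i}\,U_{n,i}e_n-\lambda\sqrt{\beta_i}\,e_n\big\|_2\le2\sqrt\delta .
\end{equation}

\emph{Step 4: the defect measure.}
Let $\mm$ be the measure attached to $(e_n)$ by Proposition~\ref{prop:defect}. It does not depend on $\delta$. Its projection to $B$ is $\mu-|v|^2dy$, so $\mm\ne0$ and this projection is dominated by $\mu$.

Let $a$ and $\psi$ be continuous with $|a|\le1$ and $0\le\psi\le1$. A change of variables gives
\[
\int|\mathcal F(a\,U_{n,i}e_n)(\eta)|^2\psi([\eta])\,d\eta=\int\big|\mathcal F\big((a\circ\varphi_{n,i})e_n\big)(\eta)\big|^2\psi\big([\eta\circ A_{n,i}^{-1}]\big)\,d\eta.
\]
By uniform continuity of $a$ and $\psi$, this tends to $\int|a|^2\psi\,d(\hat\varphi_i\mm)$. The seminorm $u\mapsto(\int|\mathcal F(au)|^2\psi)^{1/2}$ is bounded by $\|u\|_2$. So \eqref{eq:en} implies
\[
\Big|\Big(p_i\int|a|^2\psi\,d(\hat\varphi_i\mm)\Big)^{1/2}-\Big(\int\beta_i|a|^2\psi\,d\mm\Big)^{1/2}\Big|\le2\sqrt\delta .
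\]
Letting $\delta\to0$, we conclude that $p_i\,\hat\varphi_i\mm=\pi_i\,\mm$, where $\pi_i$ depends only on the point of $B$.

Summing over $i$, we see that $\mm$ is stationary, and hence a positive multiple of $\hat\mu$. Thus $p_i\,\hat\varphi_i\hat\mu=\pi_i\,\hat\mu$, which says that $\Prob(\omega_1=i\mid\hat x)=\Prob(\omega_1=i\mid x)$. Therefore $\MI(\omega_1;\hat x)=\MI(\omega_1;x)$, and $\Phi$ is rigid by Lemma~\ref{lem:entropy}. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:sobolev}
Under the hypotheses of Proposition~\ref{prop:gap}, the self-affine measure of every $\Phi'$ near $\Phi$ has a density in $W^{s,q}(\R^d)$ for some $s>0$.
\end{corollary}

\begin{proof}
Let $T=T_{\Phi'}$, and let $\mu'$ be the self-affine measure of $\Phi'$. The spectrum of $T$ in $\{|\lambda|\ge1\}$ consists of finitely many isolated eigenvalues of finite multiplicity. For every $u\in L^q(B)$, the measures $T^nu\,dy$ converge weakly to $(\int u)\mu'$. So the only possible eigenvalue in this region is $1$, and it has no Jordan block. Hence $T^n$ converges exponentially fast in operator norm.

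Take a smooth probability density $u$ supported in $B$. Then $\mu'$ has a density $f'$, and $\|T^nu-f'\|_q\le C\theta^n$ for some $\theta<1$. The chain rule gives $\|\nabla T^nu\|_q\le CK^n$ for some $K>1$. Thus
\[
\|f'(\cdot+t)-f'\|_q\le2C\theta^n+CK^n|t| .
\]
Optimizing in $n$, we bound the left side by a constant times $|t|^{s_0}$ for some $s_0>0$. Hence $f'\in W^{s,q}$ for $s<s_0$.
\end{proof}

\section{Weak separation}\label{sec:wsp}

In this section, we assume that $\Phi$ is rigid and that $\mu$ has a density $f$. We show that the field of hyperplanes varies in all possible ways along typical lines, and deduce that it has no symmetries close to the identity.

Let $\Omega=\{y\in B:0<f(y)<\infty\}$, and write $\xi(\omega)=\xi(x(\omega))$ with $\xi:\Omega\to\Pd$ Borel. We remove from $\Omega$ a null set invariant under the countable group generated by the $\varphi_i$. We may then assume that
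\begin{equation}\label{eq:equivariant}
\varphi_wy\in\Omega,\qquad\xi(\varphi_wy)=\xi(y)\circ A_w^{-1}
\end{equation}
for all $y\in\Omega$ and all words $w$. On $\Omega$, the measure $\mu$ is equivalent to Lebesgue measure.

A function or a subset of $\R^d$ is called \emph{$v$-invariant} if it is invariant under translation by $\R v$. We start with a general lemma. Its point is that the set $Y$ need not contain any open set.

\begin{lemma}\label{lem:elliptic}
Let $v_1,\dots,v_L\in\R^d$ be unit vectors. Let $\Psi_1,\dots,\Psi_L$ be vector-valued $C^1$ functions on a neighborhood $\mathcal O$ of $0\in\R^N$, with derivatives $\Lambda_l$ at $0$. Assume that
\begin{equation}\label{eq:elliptic}
\text{the only linear map $D:\R^d\to\R^N$ with $\Lambda_lDv_l=0$ for all $l$ is zero.}
\end{equation}
Let $Y\subset\R^d$ and $M:Y\to\mathcal O$ be measurable, and suppose that each $\Psi_l\circ M$ agrees almost everywhere on $Y$ with a measurable $v_l$-invariant function $\zeta_l$. Suppose also that some point $y_0$ is a density point of $\{|M|\le t\}$ for every $t>0$. Then $M$ is constant on a set of positive measure.
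\end{lemma}

\begin{proof}
Let $\gamma$ be a Gaussian measure with center $y_0$ and scalar covariance. We need three facts. Their constants depend only on the $v_l$ and $\Lambda_l$, so in proving them we may take $\gamma$ to be standard.

(a) \emph{If $m\in L^2(\gamma;\R^N)$ has mean $\bar m$, and $\zeta_l'\in L^2(\gamma)$ is $v_l$-invariant for each $l$, then}
\[
\|m-\bar m\|^2\le C\sum_l\|\Lambda_lm-\zeta_l'\|^2 .
\]
Indeed, \eqref{eq:elliptic} gives $|D|^2\le C\sum_l|\Lambda_lDv_l|^2$ for all $D$. Let $\Pi_l$ be the orthogonal projection onto the $v_l$-invariant functions. If $m$ lies in the Hermite space of degree $k\ge1$, then
\[
k\|m\|^2=\|\nabla m\|^2\le C\sum_l\|\partial_{v_l}\Lambda_lm\|^2\le Ck\sum_l\|(1-\Pi_l)\Lambda_lm\|^2 .
\]
Each $\Pi_l$ preserves the Hermite spaces, so we may divide by $k$ and sum over $k$.

(b) \emph{There is $\kappa>0$ with the following property. If $d$ of the $v_l$ form a basis, and $X_l$ are corresponding $v_l$-invariant sets with $\gamma(X_l)\le t\le1$, then $\gamma(\bigcap X_l)\le t^{1+\kappa}$.} We use the geometric Brascamp--Lieb inequality \cite{Ba}. It states that if $P_l$ are orthogonal projections with $\sum a_lP_l=\id$ and $a_l>0$, then $\int\prod(f_l\circ P_l)^{a_l}\le\prod(\int f_l)^{a_l}$ for non-negative functions $f_l$ on their ranges. For the projections onto the $d$ hyperplanes $v_l^\perp$ we have $a\sum P_l\le\id$ with some $a>1/d$. Complete this to an equality by adding projections of rank one. Take $f_l$ to be the Gaussian density, multiplied by the indicator of $X_l$ for the original projections. We get $\gamma(\bigcap X_l)\le t^{ad}$.

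(c) \emph{There is $c>0$ such that, for every $m\in\R^N$, the vectors $v_l$ with $|\Lambda_lm|\ge c|m|$ span $\R^d$.} For $m\neq0$, the $v_l$ with $\Lambda_lm\ne0$ span, by \eqref{eq:elliptic} applied to maps with image $\R m$. The claim follows by compactness.

Now let $\delta>0$ be small. Choose a closed ball $\mathcal O_0\subset\mathcal O$ about $0$ on which $\|d\Psi_l-\Lambda_l\|\le\sqrt\delta$ for all $l$. Put $Y_0=M^{-1}(\mathcal O_0)$, and choose $\gamma$ so concentrated that $\gamma(Y_0)\ge1-\delta/2$. Let $Q\ge0$ be the least number for which there is $M_0\in\mathcal O_0$ such that
\[
Y_1=\{y\in Y_0:|M(y)-M_0|\le Q\}\quad\text{satisfies}\quad\gamma(Y_1)\ge1-\delta .
\]
The minimum is attained by compactness, and it suffices to show that $Q=0$.

Suppose that $Q>0$. Put $m=1_{Y_1}(M-M_0)/Q$. Let $\zeta_l'$ equal $(\zeta_l-\Psi_l(M_0))/Q$ where this has norm at most $\|\Lambda_l\|+1$, and $0$ elsewhere. Then $|\Lambda_lm-\zeta_l'|$ is at most $\sqrt\delta$ on $Y_1$ and is bounded by a constant elsewhere. By (a), $\|m-\bar m\|^2\le C\delta$.

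The point $M_1=M_0+Q\bar m$ lies in $\mathcal O_0$ by convexity. By Chebyshev's inequality, the $v_l$-invariant sets
\[
X_l=\{|\zeta_l-\Psi_l(M_1)|\ge cQ/4\}
\]
satisfy $\gamma(X_l)\le C'\delta$, with $C'$ independent of $\delta$. Assume that $\sqrt\delta\le c/2$. By (c), almost every $y\in Y_0$ with $|M(y)-M_1|>Q/2$ lies in $d$ of the sets $X_l$ whose directions form a basis. By (b), these $y$ have measure at most $L^d(C'\delta)^{1+\kappa}$, which is less than $\delta/2$ for small $\delta$. So we may replace $(M_0,Q)$ by $(M_1,Q/2)$, contradicting minimality.
\end{proof}

\begin{lemma}\label{lem:span}
\begin{enumerate}
\item For no $t\ne0$ does $\xi$ agree almost everywhere on $\Omega$ with a $t$-invariant function.
\item For almost every $\omega$, no non-zero vector is annihilated by $\xi(y)$ for almost all $y$ in $\Omega\cap(x(\omega)+E_d(\omega))$, with respect to length.
\end{enumerate}
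\end{lemma}

\begin{proof}
(1) If $t$ has this property, then so has each $A_w^{-1}t$, by \eqref{eq:equivariant}. These vectors span $\R^d$. Apply Lemma~\ref{lem:elliptic} at a point of approximate continuity of $\xi$, with $M$ equal to $\xi$ in a chart and $\Psi_l=\id$. We find that the law of $\xi$ has an atom, contrary to Proposition~\ref{prop:oseledets}(2).

(2) For a past $\omega^-$ and $y\in\R^d$, let $K_{\omega^-}(y)$ be the space of vectors annihilated by $\xi$ almost everywhere on $\Omega\cap(y+E_d(\omega^-))$. It is constant along lines parallel to $E_d(\omega^-)$. Put $K(\omega)=K_{\omega^-}(x(\omega))$.

By \eqref{eq:equivariant} we have $A_{\omega_1}^{-1}K(\omega)\subset K(\sigma\omega)$. The dimensions of the two sides have the same law, so equality holds almost surely. Hence $K$ is a sum of Oseledets lines.

Suppose that $K\ne0$, and let $j$ be the largest index that occurs. Almost surely $\xi(\omega)$ does not annihilate $E_d(\omega)$, and $x$ is independent of the past. Fubini's theorem therefore shows that $E_d\not\subset K$. So $j<d$, and almost surely
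\begin{equation}\label{eq:Ej}
F_j(\omega)\cap G_j(\omega^-)=E_j(\omega)=K_{\omega^-}(x(\omega))\cap G_j(\omega^-).
\end{equation}
Choose a countable set $\mathcal P$ of pasts, for each of which \eqref{eq:Ej} holds for almost every future, and whose flags are dense in the support of the law of $(G_j)_j$. These flags are Zariski dense.

Let $V_0$ be any subspace of dimension $j$. We claim that
\begin{equation}\label{eq:tensors}
\R^d\otimes V_0=\sum G_d\otimes(V_0\cap G_j),
\end{equation}
where the sum is over the flags from $\mathcal P$ with $\dim(V_0\cap G_j)=1$. By Zariski density, we may sum instead over all flags with this property. Given $0\ne a\in V_0$ and $v\notin V_0$, choose a complement $W$ of $V_0$ containing $v$, and take $G_j=\R a\oplus W$ and $G_d=\R v$. Then $v\otimes a$ lies in the sum, and such tensors span $\R^d\otimes V_0$. This proves \eqref{eq:tensors}.

In particular, $F_j(\omega)$ is spanned by the lines \eqref{eq:Ej} as $\omega^-$ runs over $\mathcal P$. So $F_j(\omega)=V(x(\omega))$ for a measurable function $V$ on $\Omega$. For each past in $\mathcal P$, the function $V\cap G_j$ agrees almost everywhere with a function constant along $G_d$.

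Let $y_0$ be a density point of $\Omega$ at which $V$ is approximately continuous. Put $V_0=V(y_0)$, and fix a complement $W$ of $V_0$. Subspaces near $V_0$ are graphs of maps $M\in\operatorname{Hom}(V_0,W)$. By \eqref{eq:tensors}, we can choose finitely many flags from $\mathcal P$, with $G_d=\R v_l$ and $V_0\cap G_j=\R a_l$, such that the tensors $v_l\otimes a_l$ span $\R^d\otimes V_0$.

For the $l$th flag and small $M$, the graph of $M$ meets $G_j$ in a line. This line has a generator $a_l(M)+Ma_l(M)$, where $a_l(M)\in V_0$ is normalized by a fixed linear form and $a_l(0)=a_l$. The function $\Psi_l(M)=Ma_l(M)$ is smooth, depends only on the line, and has derivative $M\mapsto Ma_l$ at $0$. Thus \eqref{eq:elliptic} holds. By Lemma~\ref{lem:elliptic}, $V$ is constant on a set of positive measure. This contradicts Proposition~\ref{prop:oseledets}(2).
\end{proof}

Call an invertible affine map $g$ a \emph{symmetry} if $\xi(gy)=\xi(y)\circ Dg^{-1}$ for almost all $y\in\Omega\cap g^{-1}\Omega$. By \eqref{eq:equivariant}, each $\varphi_u^{-1}\varphi_w$ is a symmetry, and if $g$ is a symmetry then so is $\varphi_w^{-1}g\varphi_w$. The symmetries form a closed subset of the affine group, because composition of a measurable function with $g$ is locally continuous in measure. They need not form a group.

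\begin{proposition}\label{prop:wsp}
The identity is an isolated point of the set of symmetries. In particular, $\Phi$ has the weak separation property.
\end{proposition}

\begin{proof}
Suppose that $g_k\to\id$ are symmetries with $g_k\ne\id$. After passing to a subsequence, the set
\[
Z_k=\{y\in\Omega:g_k^my\notin\Omega\text{ for some }1\le m\le k\}
\]
has $\mu(Z_k)\le1/k$. For $m\le k$, the map $g_k^m$ satisfies the defining identity of a symmetry almost everywhere on $\Omega\setminus Z_k$.

For an affine vector field $X$, put $\|X\|=\sup_B|X|$ and $X^w=A_w^{-1}X\circ\varphi_w$. Thus $\varphi_w^{-1}g\varphi_w-\id=(g-\id)^w$. Fix a small $\varepsilon>0$, and let $k$ be large. The norm of $(g_k-\id)^{\omega|n}$ tends to infinity almost surely, since the value of this field at $x(\sigma^n\omega)$ is $A_{\omega|n}^{-1}(g_kx-x)$. At each step the norm grows by a factor of at most $C=\max_i\|A_i^{-1}\|$. Stop when it first reaches $\varepsilon$.

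We have $\mu=\sum p_w\,\varphi_w\mu$, where the sum is over the stopped words. So one of these words satisfies $\mu(\varphi_w^{-1}Z_k)\le1/k$. The map $\tilde g_k=\varphi_w^{-1}g_k\varphi_w$ has $\varepsilon\le\|\tilde g_k-\id\|\le C\varepsilon$, and its first $k$ powers satisfy the identity of a symmetry off $\varphi_w^{-1}Z_k$. Hence every positive power of a limit point $g^{(\varepsilon)}$ of the $\tilde g_k$ is a symmetry.

Now let $\varepsilon\to0$, and let $X$ be a limit point of $(g^{(\varepsilon)}-\id)/\|g^{(\varepsilon)}-\id\|$. Then $X\ne0$, and the flow $\exp(sX)$ consists of symmetries for all $s\ge0$. Let $\mathcal X$ be the set of affine vector fields with this last property. It is a non-zero closed cone, stable under $X\mapsto X^w$. Its linear span is therefore invariant under the Zariski closure $\mathbf G$ of the group generated by the $\varphi_i$.

The translations in $\mathbf G$ form a subspace of $\R^d$ invariant under the $A_i$. If this subspace were zero, then $\mathbf G$ would be reductive and would fix a point, and $\mu$ would be a point mass. So $\mathbf G$ contains all translations. Since $X(\cdot+t)-X$ is the constant field $(DX)t$, the span of $\mathcal X$ contains a non-zero constant field. By Lemma~\ref{lem:span}(2), $\xi$ does not annihilate this field almost everywhere. Hence some $X\in\mathcal X$ has $X(x(\omega))\notin F_{d-1}(\omega)$ with positive probability.

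Take a typical such $\omega$. The value $A_{\omega|n}^{-1}X(x(\omega))$ of $X^{\omega|n}$ at $x(\sigma^n\omega)$ grows at the exponential rate $\chi_d$. The linear part $A_{\omega|n}^{-1}(DX)A_{\omega|n}$ grows at a rate of at most $\chi_d-\chi_1$. After normalizing and passing to a limit, we find a constant field $t\ne0$ in $\mathcal X$. So for each $s\ge0$ we have $\xi(y+st)=\xi(y)$ for almost all $y$ such that both points lie in $\Omega$. By Fubini's theorem, this contradicts Lemma~\ref{lem:span}(1).
\end{proof}

\section{Integrability of the density}\label{sec:main}

In this section, we bound the density of a rigid system and prove the main theorem.

For $g$ in the semigroup generated by the $\varphi_i$, let $\mathcal V_g$ be the event that $\varphi_{\omega|n}=g$ for some $n$. Put
\[
\mathsf G(g)=\Prob(\mathcal V_g)=\sum_{w:\,\varphi_w=g}p_w,\qquad\Delta(g)=\mathsf G(g)/J(g).
\]
The two expressions for $\mathsf G$ agree because no word representing $g$ is a proper prefix of another. For the same reason, $\mathsf G(gg')\ge\mathsf G(g)\mathsf G(g')$. If $\mu$ has density $f$, then Bayes' formula reads
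\begin{equation}\label{eq:bayes}
\Prob(\mathcal V_g\mid x)=\Delta(g)\,\frac{f(g^{-1}x)}{f(x)}.
\end{equation}
In particular, $f(gy)\ge\Delta(g)f(y)$ for almost every $y$.

The next lemma is the key step. It says that, at many scales, a single cylinder accounts for a definite share of the density.

\begin{lemma}\label{lem:multiplicity}
Suppose that $\Phi$ is rigid and that $\mu$ has a density $f$. There are constants $N$ and $C$ such that, for $\mu$-almost every $x$, infinitely many $g$ satisfy
\[
\Prob(\mathcal V_g\mid x)\ge\frac1{2N}\quad\text{and}\quad f(g^{-1}x)\le C .
\]
\end{lemma}

\begin{proof}
Let $v(\omega)$ be a unit vector in $E_d(\omega)$ depending only on the past, and put $r_n(\omega)=1/|A_{\omega|n}^{-1}v(\omega)|$. There are constants $0<\alpha_0\le\alpha_1<1$ with $\alpha_0\le r_{n+1}/r_n\le\alpha_1$. For $0<r<1$, let $n(r)$ be the first $n$ with $r_n\le r$, and put $g_r(\omega)=\varphi_{\omega|n(r)}$. Then $\alpha_0r<r_{n(r)}\le r$.

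If $\xi(y)$ does not annihilate $v$, let $\xi_v(y)$ be its representative with value $1$ at $v$. Let $R$ be the diameter of $B$. Let $\mathcal B$ be the set of $\omega$ for which $x=x(\omega)\in\Omega$ and $v=v(\omega)$ satisfy the following conditions.
\begin{enumerate}
\item[(i)] For each unit vector $z$, the set of $|s|\le R$ with $x+sv\in\Omega$ and $|\xi_v(x+sv)z|\ge c$ has length at least $c$.
\item[(ii)] For $0<t\le\varepsilon$, we have $x+sv\in\Omega$ and $\|\xi_v(x+sv)\|\le C$ for all $|s|\le t$ outside a set of length less than $ct/R$.
\item[(iii)] We have $f(x)\le C$.
\end{enumerate}
By Lemma~\ref{lem:span}(2) and compactness of the sphere, (i) holds almost surely for some $c=c(\omega)>0$. For (ii) we apply the Lebesgue density theorem on the line $x+\R v$. Choosing first $c$, then $C$, and then $\varepsilon<R$, we can therefore arrange that
\begin{equation}\label{eq:bad}
\Prob(\mathcal B^c)\,\frac{\log\alpha_0}{\log\alpha_1}\le\frac16 .
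\end{equation}
Put $K=R/(\alpha_0\varepsilon)$. For $r<1/K$, call $\omega$ \emph{$r$-good} if both $\sigma^{n(r)}\omega$ and $\sigma^{n(Kr)}\omega$ lie in $\mathcal B$.

We first compare two $r$-good sequences $\omega$ and $\omega'$ that have the same past and the same point $x$. They share the vector $v$. For any $n$, put $y=x(\sigma^n\omega)$ and $\tilde v=r_nA_{\omega|n}^{-1}v=\pm v(\sigma^n\omega)$. By \eqref{eq:equivariant}, if $y+s\tilde v\in\Omega$ then
\begin{equation}\label{eq:transfer}
x+r_nsv\in\Omega,\qquad\xi_v(x+r_nsv)=r_n\,\xi_{\tilde v}(y+s\tilde v)\circ A_{\omega|n}^{-1}.
\end{equation}
Let $w$ be the word of $\omega$ stopped at scale $r$, and let $w'$ be the word of $\omega'$ stopped at scale $Kr$. Write $\ell$ and $\ell'$ for the corresponding values of $r_n$. Then $R\ell\le\varepsilon\ell'$ and $\ell'/\ell\le K/\alpha_0$.

Fix $z\ne0$. By (i) and \eqref{eq:transfer} for $\omega$, the inequality
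\[
|\xi_v(x+sv)z|\ge c\,\ell\,|A_w^{-1}z|
\]
holds on a subset of $[-R\ell,R\ell]$ of length at least $c\ell$. By (ii) with $t=R\ell/\ell'$ and \eqref{eq:transfer} for $\omega'$, the inequality
\[
|\xi_v(x+sv)z|\le C\,\ell'\,|A_{w'}^{-1}z|
\]
holds on this interval outside a set of length less than $c\ell$. Both hold for some $s$, so $\|A_w^{-1}A_{w'}\|\le CK/(c\alpha_0)$.

The word of $\omega'$ stopped at scale $r$ extends $w'$, and the $A_i$ are contractions. Hence the linear part of $g_r(\omega)^{-1}g_r(\omega')$ obeys the same bound. By symmetry, so does its inverse. Moreover, this map sends a point of $B$ into $B$. It therefore lies in a compact subset of the affine group that is independent of $r$, $x$ and the past. By Proposition~\ref{prop:wsp}, there is a constant $N$ such that \emph{$g_r$ takes at most $N$ values on the $r$-good sequences with a given past and a given $x$.}

It remains to find good scales. For each $n$, the set of $t$ with $n(e^{-t})=n$ is an interval of length at most $|\log\alpha_0|$. Also $n(e^{-t})\le1+t/|\log\alpha_1|$. By Birkhoff's theorem and \eqref{eq:bad}, for almost every $\omega$ the set of $t$ for which $\omega$ is $e^{-t}$-good has lower density at least $2/3$. By Fatou's lemma, for almost every pair $(\omega^-,x)$ there are arbitrarily small $r$ with
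\[
\Prob(\omega\text{ is $r$-good}\mid\omega^-,x)\ge1/2 .
\]
For each such $r$, some $g$ satisfies $\Prob(\omega\text{ is $r$-good and }g_r=g\mid\omega^-,x)\ge1/(2N)$. Since the past is independent of the future, it follows that $\Prob(\mathcal V_g\mid x)\ge1/(2N)$. Condition (iii) gives $f(g^{-1}x)\le C$. Finally $\|Dg^{-1}\|\ge1/r$, so infinitely many distinct $g$ arise.
\end{proof}

\begin{proposition}\label{prop:bounded}
If $\Phi$ is rigid and $\mu$ has a density $f$, then $f$ is bounded and $h\le\chi$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:multiplicity} and \eqref{eq:bayes}, for $\mu$-almost every $x$ there are infinitely many $g$ with
\begin{equation}\label{eq:fD}
\Prob(\mathcal V_g\mid x)\ge\frac1{2N},\qquad f(x)\le2NC\,\Delta(g).
\end{equation}
Given $x$, infinitely many of these events $\mathcal V_g$ occur with probability at least $1/(2N)$. Since $f(x)>0$, there are $c>0$ and an event $\mathcal E$ of positive probability on which $\Delta(\varphi_{\omega|n})\ge c$ for infinitely many $n$.

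Choose $c'>0$ with $\mu(f\ge c')>0$, and let $g_0$ be any element of the semigroup. For almost every $y$ we have $f(gg_0y)\ge\Delta(g)\Delta(g_0)f(y)$. Hence, whenever $\Delta(\varphi_{\omega|n})\ge c$,
\[
\Prob\big(f(x)\ge cc'\Delta(g_0)\ \big|\ \omega_1,\dots,\omega_n\big)\ge\mathsf G(g_0)\,\mu(f\ge c')>0 .
\]
By L\'evy's zero--one law, $f(x(\omega))\ge cc'\Delta(g_0)$ almost surely on $\mathcal E$. There are countably many $g_0$, and $f$ is finite almost everywhere. So $\sup_g\Delta(g)<\infty$, and $f$ is bounded by \eqref{eq:fD}.

To bound $h$, we compare entropy with the decay of the Green function, as in \cite{BHM}. By Kingman's theorem, $-\frac1n\log\mathsf G(\varphi_{\omega|n})$ converges almost surely and in $L^1$ to a constant $h'$. On $\mathcal E$ we have $\mathsf G(\varphi_{\omega|n})\ge cJ(\varphi_{\omega|n})$ infinitely often, so $h'\le\chi$.

Comparing determinants, we see that any word representing a value of $\varphi_{\omega|n}$ has length at most $C_1n$, for a constant $C_1$. The sum of $\mathsf G(g)$ over these values is therefore at most $C_1n$. Gibbs' inequality now gives
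\[
H(\varphi_{\omega|n})\le-\int\log\mathsf G(\varphi_{\omega|n})\,d\Prob+\log(C_1n).
\]
Hence $h\le h'\le\chi$.
\end{proof}

We can now assemble the proof of the main result.

\begin{theorem}[Theorem~\ref{thm:intro}]\label{thm:main}
Let $\Phi$ be a Zariski dense system whose self-affine measure has a density $f$. Then $h\ge\chi$. If $h=\chi$, then $f$ is bounded and $\Phi$ has the weak separation property. If $h>\chi$, then there is $q>1$ such that the self-affine measure of every system near $\Phi$ has a density in $W^{s,q}(\R^d)$ for some $s>0$. In both cases $f\in L^q(\R^d)$ for some $q>1$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:entropy}, we have $\chi=\MI(\omega_1;x)\le\MI(\omega_1;\hat x)\le h$.

If $h=\chi$, the same lemma shows that $\Phi$ is rigid. Propositions~\ref{prop:wsp} and~\ref{prop:bounded} then give weak separation and boundedness.

If $h>\chi$, then $\Phi$ is not rigid, by Proposition~\ref{prop:bounded}. So Corollary~\ref{cor:sobolev} applies.
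\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
The condition $H(p)>\chi$ says that the Lyapunov dimension exceeds $d$. Since $\|A_i\|<1/2$, the theorem of \cite{JPS} shows that $\mu$ is absolutely continuous for almost all $(b_i)$. By Theorem~\ref{thm:main}, it suffices to check that $h=H(p)$ for almost all $(b_i)$. For this we show that distinct words $u$ and $w$ almost always give distinct maps.

This is clear if one word is a prefix of the other. Otherwise we cancel their common prefix and assume that $u_1\ne w_1$. The vector $\varphi_u(0)-\varphi_w(0)$ is linear in $(b_i)$. Take $b_{u_1}=-b_{w_1}$ to be a unit vector and the other $b_i$ to be zero. The norm of this vector then exceeds $2-2\sum_{n\ge1}2^{-n}=0$. So it vanishes only on a proper subspace of translations.
\end{proof}

\begin{remark}\label{rem:example}
Both cases of Theorem~\ref{thm:intro} occur, the second by Corollary~\ref{cor:intro}. For the first, divide the sides of an equilateral triangle cyclically in the ratio $t:1-t$, where $t\ne1/2$ is close to $1/2$. Joining the division points cuts it into four triangles. Map the original triangle affinely onto each piece, with linear parts close to $\pm\frac12\id$, and weight the maps by area. The self-affine measure is normalized Lebesgue measure, and $h=\chi$.

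The three corner maps have eigenvalues $t$ and $1-t$, and their eigenlines are the three pairs of side directions. So the system is Zariski dense. Shrinking the linear parts slightly gives $\sum_i|\det A_i|<1$, and the self-affine measure becomes singular.
\end{remark}

\end{document}
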